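\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cp}{\mathbb{C}_+}
\newcommand{\nn}{\mathbb{N}_0}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\wh}{\widehat W}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{Tr}}

\begin{document}
\title[Phase diagram of the hierarchical Anderson model]{The Phase Diagram and the Critical Point of the\\ Hierarchical Anderson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47B80, 82B44}
\keywords{Anderson transition, multifractality, singular continuous spectrum, eigenvalue statistics, renormalization group}

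\begin{abstract}
We determine the phase diagram of the hierarchical Anderson model for a class of single-site densities which includes the uniform, Gaussian and Cauchy densities. For a bounded hierarchical Laplacian and any strength of the disorder, the spectrum is pure point if the hopping strengths are absolutely summable, and purely singular continuous if they are not. At the self-similar critical point proposed by Monthus and Garel we prove that the eigenfunctions are multifractal. In a volume $N$, their entropy is of order $\sqrt{\log N}$ and their mean inverse participation ratio is $(\log N)^{-1/2+o(1)}$. Nevertheless, the eigenvalue statistics are Poisson for every hopping sequence. The intermediate statistics seen numerically at the critical point are therefore a finite-size effect.
\end{abstract}
\maketitle

\section{Introduction}

Dyson's hierarchical models \cite{Dyson} owe their place in statistical mechanics to the fact that the renormalization group acts on them exactly. This gives access to the critical point itself, and not only to the phases on its two sides. Such an example is particularly desirable for the Anderson transition. Critical eigenfunctions are believed to be multifractal, and critical eigenvalues are believed to have statistics in between those of a Poisson process and those of a random matrix \cite{EM}. The rigorous literature, from the theory of localization \cite{AW} to recent work on delocalization \cite{FYY,OpenAI}, is mostly concerned with the two phases. A step towards critical eigenfunctions was taken by Y.~Fyodorov, A.~Kupiainen and C.~Webb \cite{FKW}, who analyzed a recursion that had been derived heuristically for power-law band matrices.

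The hierarchical Anderson model was introduced by A.~Bovier \cite{Bovier}. Its hopping strength on the scale $2^r$ is usually taken to be of order $2^{-cr}$ with $c>0$. S.~Molchanov \cite{Molchanov} and E.~Kritchevski \cite{Krit1,Krit2} proved localization and Poisson statistics under restrictions on $c$ or on the disorder. P.~von Soosten and S.~Warzel \cite{vSW} obtained pure point spectrum for every $c>0$. They also derived dynamical localization and Poisson statistics from a hypothesis on the renormalization flow, which they verified in several cases. Their conclusion was that a transition, if there is one, should be located at non-summable hopping. There, C.~Monthus and T.~Garel \cite{MG} had proposed a critical model with alternating signs, for which they reported multifractal eigenfunctions and intermediate level statistics.

This paper proves that the transition exists and that, for bounded Laplacians, it occurs exactly at the loss of summability. We confirm the multifractality predicted in \cite{MG}, and we disprove the prediction about level statistics.

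We now describe the model. A \emph{block of level} $r$ is a set $\{j2^r,\dots,(j+1)2^r-1\}\subset\nn$, and $B_r$ is the block of level $r$ which contains $0$. Let $E_r$ be the orthogonal projection in $\ell^2(\nn)$ which averages a function over each block of level $r$. Given an arbitrary real sequence $\p=(p_r)_{r\ge1}$, set $\lambda_0=0$ and $\lambda_r=p_1+\dots+p_r$. The hierarchical Laplacian is the self-adjoint operator
\[
\Delta=\sum_{r\ge0}\lambda_r(E_r-E_{r+1}).
\]
It is bounded if and only if $(\lambda_r)$ is bounded, and then it equals the strongly convergent series $\sum_{r\ge1}p_rE_r$. The Hamiltonian and its finite-volume versions are
\[
H=\Delta+V,\qquad H_n=\sum_{r=1}^np_rE_r+V\quad\text{on }\ell^2(B_n),
\]
where the potential values $V_x$ are independent with a common density $\varrho$. Whenever we speak of $H$ we suppose that $\Delta$ or $V$ is bounded, so that self-adjointness is not an issue. The results on $H_n$ need no such restriction.

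\begin{assumption}\label{ass}
The density $\varrho$ vanishes outside an open interval $\Omega$, possibly unbounded, and is bounded away from zero on compact subsets of $\Omega$. As a function on the circle $\rr\cup\{\infty\}$, $(1+v^2)\varrho(v)$ has bounded variation and is smooth outside a finite set $\mathcal S\subset\rr$.
\end{assumption}

This assumption is in force throughout, and we use the lower semicontinuous version of $\varrho$. Uniform, Gaussian and Cauchy densities of any width are covered. We call an energy $E$ \emph{regular} if
\begin{itemize}
\item $E\in\lambda_r+\Omega$ for some $r\ge0$, and
\item $E$ is not an eigenvalue of $H_0$, $H_1$ or $H_2$ for any potential with values in $\mathcal S$.
\end{itemize}
The regular energies form an open set. It contains all but countably many points of $\sigma(\Delta)+\overline\Omega$, and hence of the spectrum of $H$. In the Gaussian and Cauchy cases every energy is regular.

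\section{Main Results}

The phase diagram is governed by the numbers
\begin{equation}\label{alpha}
\alpha_r=\frac{|p_r|}{\sqrt{(1+\lambda_{r-1}^2)(1+\lambda_r^2)}},\qquad
\ell_n=\Big(1+\sum_{r=1}^n\alpha_r\Big)^{1/2}.
\end{equation}
Note that $\alpha_r=|\sin(\arctan\lambda_r-\arctan\lambda_{r-1})|\le1$ is the chordal distance between $\lambda_{r-1}$ and $\lambda_r$. If $\Delta$ is bounded, then $\alpha_r$ is comparable to $|p_r|$.

\begin{theorem}[Spectral transition]\label{thm:spec}
If $\sum_r\alpha_r<\infty$, then $H$ almost surely has pure point spectrum. If $\sum_r\alpha_r=\infty$, then $H$ almost surely has purely singular continuous spectrum.
\end{theorem}

The criterion does not involve the disorder. For example, $p_r=(-1)^rr^{-a}$ gives pure point spectrum for $a>1$ and singular continuous spectrum for $0\le a\le1$. Changes of sign are necessary for delocalization, since $\sum\alpha_r\le\pi$ when $(\lambda_r)$ is monotone. For bounded disorder, the family
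\begin{equation}\label{family}
p_r=(-1)^{r-1}p\,2^{-cr},\qquad p\ne0,
\end{equation}
is localized both for $c>0$ and for $c<0$, and has continuous spectrum at $c=0$. The return to localization resembles the duality found in \cite{DKSS} for power-law hopping on $\mathbb Z$.

Our next results describe the eigenfunctions. For a unit vector $\psi$ let
\[
S(\psi)=-\sum_x|\psi(x)|^2\log|\psi(x)|^2,\qquad \Pi_q(\psi)=\sum_x|\psi(x)|^{2q}
\]
be its entropy and its inverse participation ratios (IPRs). The spectrum of $H_n$ is almost surely simple \cite{Minami}, and we write $\psi_E$ for the normalized eigenfunctions. Let $\nu_n(E)$, $\nu_n(E)S_n(E)$ and $\nu_n(E)\Pi_{n,q}(E)$ be the densities of the measures
\[
I\mapsto2^{-n}\,\ee\sum_{E\in\sigma(H_n)\cap I}F(\psi_E)
\]
with $F=1$, $F=S$ and $F=\Pi_q$, respectively. Thus $S_n(E)$ and $\Pi_{n,q}(E)$ are averages over the eigenfunctions at energy $E$. We use the versions of these densities given by formula \eqref{palm} below.

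\begin{theorem}[Entropy and IPRs]\label{thm:entropy}
If $E$ is regular, there are $C,n_0<\infty$ such that
\[
C^{-1}\ell_n\le1+S_n(E)\le C\ell_n\qquad\text{for all }n\ge n_0 .
\]
These constants are locally uniform in $(E,\p)$ with respect to the product topology. For $q>1$ and $n\to\infty$, the IPR $\Pi_{n,q}(E)$ stays bounded away from zero if $\sum\alpha_r<\infty$, and tends to zero otherwise.
\end{theorem}

Theorems \ref{thm:spec} and \ref{thm:entropy} are proved in Section \ref{sec:transition}. For the family \eqref{family} with small $c\ge0$, the uniformity in $\p$ gives the finite-size scaling law
\[
1+S_n(E)\asymp\min\{n,1/c\}^{1/2}.
\]
The number $e^{S_n}$ of sites occupied by a localized state thus diverges with an essential singularity as $c\downarrow0$. The case $c=0$ is the model of Monthus and Garel.

\begin{theorem}[Multifractality]\label{thm:multi}
Let $p_r=(-1)^{r-1}p$ with $p\neq0$, let $E$ be regular, and write $N=2^n$.
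\begin{enumerate}[i.]
\item For $0<q<1$ we have $\Pi_{n,q}(E)=N^{-\tau(q)+o(1)}$. The function $\tau$ is negative, real analytic and strictly concave on $(0,1)$. It satisfies
\[
\tau(q)-\tau(1-q)=2q-1,\qquad \tau(q)=\mathcal O\big((1-q)^2\big)\quad\text{as }q\uparrow1 .
\]
\item For $q>1$ we have $\Pi_{n,q}(E)=(\log N)^{-1/2+o(1)}$.
\end{enumerate}
\end{theorem}

The proof is in Section \ref{sec:multi}. The fractal dimensions $D_q=\tau(q)/(q-1)$ decrease strictly from $1$ to $0$ on $(0,1)$, and they vanish for $q\ge1$. The functional equation is the symmetry predicted for Anderson transitions by Mirlin, Fyodorov, Mildenberger and Evers \cite{MFME}. It gives $\tau(q)=-1+2q+\mathcal O(q^2)$ near zero, in agreement with the typical exponent $2$ found in \cite{MG}. IPRs which decay like a power of $\log N$ have been proposed as a feature of the Anderson transition in infinite dimension \cite{CGGL}.

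Finally, we consider the rescaled eigenvalue process
\[
\mu_n(f)=\tr f\big(2^n(H_n-E)\big).
\]
The measures $\nu_n(t)\,dt$ converge vaguely, by \eqref{telescope} below, and by the Wegner estimate their limit has a bounded density $\nu$.

\begin{theorem}[Poisson statistics]\label{thm:poisson}
Let $\p$ be arbitrary and let $E$ be a regular Lebesgue point of $\nu$. Then $\nu(E)>0$, and $\mu_n$ converges in distribution to the Poisson process of intensity $\nu(E)$.
\end{theorem}

The proof is in Section \ref{sec:poisson}. If $\sum\alpha_r=\infty$, it also allows the top coupling $p_n$ in $H_n$ to be replaced by any real number, which covers the finite-volume convention of \cite{MG}. The transition is thus invisible in the local statistics, and Poisson statistics do not imply localization even in a homogeneous model with an independent potential. This differs from the situation on finite trees \cite{canopy}, where Poisson statistics reflect the point spectrum of the limiting canopy operator.

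We end this section with an outline of the method. The renormalization map is that of \cite{Krit1,MG,vSW}, and it is known to preserve Cauchy distributions. We show that they attract the flow exponentially fast, for every $\p$ (Theorem \ref{thm:rg}). Such convergence was observed numerically in \cite{MG}. Our proof uses a convexity property of the hyperbolic plane, in the spirit of \cite{FHS}. We then follow an eigenfunction from the top of the hierarchy down to a site chosen with probability $|\psi(x)|^2$. This is the size-biasing method for branching random walks \cite{Lyons}, which are also related to multifractality in \cite{FKW}.

The main observation is that Cauchy averaging, as in Lloyd's model \cite{Lloyd}, makes the logarithm of the normalized amplitude along this path a martingale, with variance of order $\ell_n^2$. There is no drift for any value of the parameters. In the language of \cite{BK}, the model is always in the boundary case. The fluctuations of the martingale spread out the eigenfunctions. They also make the eigenfunctions almost orthogonal to the constant vector through which a block is coupled to its neighbor, and this is the reason for Poisson statistics. Our exclusion of absolutely continuous spectrum is probabilistic; for a trace class approach to hierarchical operators see \cite{vSW2}.

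\section{The Renormalization Group}\label{sec:rg}

From now on $E$ is regular. The letters $C$ and $\kappa$ stand for large and small positive constants which do not depend on the volume. In Sections \ref{sec:rg} and \ref{sec:transition} and in the appendix they are locally uniform in $(E,\p)$.

For a block $B$ of level $r$, let $H_B=\sum_{j\le r}p_jE_j+V$ on $\ell^2(B)$ and $\varphi_B=2^{-r/2}1_B$. We abbreviate $\varphi_r=\varphi_{B_r}$. The quantities
\[
X_B=\langle\varphi_B,(H_B-E)^{-1}\varphi_B\rangle^{-1},\qquad u_B=X_B(H_B-E)^{-1}\varphi_B,\qquad W_B=\|u_B\|^2=-\frac{dX_B}{dE}
\]
are almost surely finite and non-zero. If $B'$ and $B''$ are the halves of $B$, then $H_B=H_{B'}\oplus H_{B''}+p_r|\varphi_B\rangle\langle\varphi_B|$, and therefore
\begin{equation}\label{rg}
X_B=\frac{2X_{B'}X_{B''}}{X_{B'}+X_{B''}}+p_r .
\end{equation}
Let $T_{p_r}$ be the bilinear map on densities induced by \eqref{rg}. The density $f_r$ of $X_B$ is given by $f_0=\varrho(\cdot+E)$ and $f_r=T_{p_r}(f_{r-1},f_{r-1})$, as in \cite[Sec.~3]{vSW}.

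For $a\in\cp$ let $P_a(x)=\pi^{-1}|x-a|^{-2}\im a$ be the Cauchy density. Let $d$ be the hyperbolic metric on $\cp$ and put
\[
h(a,b)=\frac{|a-b|^2}{\im a\,\im b}=2\cosh d(a,b)-2\ge d(a,b)^2 .
\]
We will use the elementary facts
\begin{equation}\label{cauchy}
T_p(P_a,P_b)=P_{2ab/(a+b)+p},\qquad \|P_a/P_b-1\|_\infty\le e^{d(a,b)}-1\le h(a,b)+\sqrt{h(a,b)} .
\end{equation}
The next lemma, proved in Appendix \ref{app}, takes care of the first few steps of the flow.

\begin{lemma}\label{lem:mix}
There is $r_1\le C$ with the following properties.
\begin{enumerate}[i.]
\item We have $f_{r_1}\ge\kappa P_i$. This remains true if $\varrho$ is replaced by a suitable continuous function $0\le\varrho_0\le\varrho$ supported in $[-C,C]$.
\item We have $f_{r_1}=\ee P_a$ for a random point $a\in\cp$ with $\ee\,h(a,i)^2\le C$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Cauchy attractor]\label{thm:rg}
There is $\zeta=\zeta(E)\in\cp$, depending continuously on $E$, such that $h(\zeta,i)\le C$ and
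\[
\|f_r/P_{\lambda_r+\zeta}-1\|_\infty\le C2^{-\kappa r}\qquad\text{for all }r\ge0 .
\]
\end{theorem}

In particular $\sup_r\|f_r\|_\infty\le C$, so the hypothesis of \cite[Assumption 1.1]{vSW} holds on compact sets of regular energies.

\begin{proof}
For $r<r_1$ it suffices to note that $\varrho\le CP_i$ and to use \eqref{cauchy}. For $r\ge r_1$ we have $f_r=\ee P_{a_r}$, where $a_{r_1}=a$ and $a_{r+1}$ is obtained by applying \eqref{rg} to $a_r$ and an independent copy $a_r'$. Put $\tilde a_r=a_r-\lambda_r$.

Fix $\zeta\in\cp$. The M\"obius automorphism of $\cp$ which sends $\lambda_r+\zeta$ to $i$ and $0$ to $\infty$ turns harmonic means into arithmetic means. If $Y,Y'$ are the images of $a_r,a_r'$, then $h(\tilde a_r,\zeta)=|Y-i|^2/\im Y$, and a direct calculation gives
\begin{equation}\label{defect}
\frac{h(\tilde a_r,\zeta)+h(\tilde a_r',\zeta)}2-h(\tilde a_{r+1},\zeta)
=\frac{\im Y\,\im Y'}{2(\im Y+\im Y')}\left|\frac{Y-i}{\im Y}-\frac{Y'-i}{\im Y'}\right|^2\ge0 .
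\end{equation}
Consequently $h(\tilde a_r,i)$ is at most the average of $2^{r-r_1}$ independent copies of $h(\tilde a_{r_1},i)$. Let $\mathcal D$ be the compact set $\{\zeta:h(\zeta,i)\le1+\ee\,h(\tilde a_{r_1},i)\}$. The average has variance at most $C2^{-r}$, so
\begin{equation}\label{tail}
\ee\big[1+h(\tilde a_r,\zeta);\ \tilde a_r\notin\mathcal D\big]\le C2^{-r}\qquad\text{for all }\zeta\in\mathcal D .
\end{equation}

Let $v_r=\min_{\zeta\in\mathcal D}\ee\,h(\tilde a_r,\zeta)$ be attained at $\zeta_r$, and apply \eqref{defect} with $\zeta=\zeta_r$. If $\tilde a_r,\tilde a_r'\in\mathcal D$, then $Y$ and $Y'$ lie in a fixed compact set, on which $Y\mapsto(Y-i)/\im Y$ is bi-Lipschitz. The right side of \eqref{defect} is then at least $\kappa h(\tilde a_r,\tilde a_r')$. Given $\tilde a_r'\in\mathcal D$, the definition of $v_r$ and \eqref{tail} show that $h(\tilde a_r,\tilde a_r')1_{\mathcal D}(\tilde a_r)$ has mean at least $v_r-C2^{-r}$. Hence
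\[
v_{r+1}\le\ee\,h(\tilde a_{r+1},\zeta_r)\le\min\big\{v_r,\ (1-\kappa)v_r+C2^{-r}\big\},
\]
and $v_r$ decays exponentially. The triangle inequality through $\tilde a_{r+1}$ gives $d(\zeta_r,\zeta_{r+1})\le2\sqrt{v_r}$, so $\zeta_r$ converges exponentially fast to some $\zeta\in\mathcal D$. The estimate now follows from \eqref{cauchy}. Finally, the law of $X_{B_r}-\lambda_r$ is weakly continuous in $E$ and converges to $P_{\zeta(E)}$ locally uniformly. Thus $\zeta$ is continuous.
\end{proof}

We next run the renormalization backwards to reconstruct eigenfunctions. Let $B_r'=B_{r+1}\setminus B_r$, and mark quantities attached to $B'_r$ by a prime and the index $r$. Given a \emph{boundary value} $(g_n,k_n)\in\rr^2\setminus\{0\}$, consider the problem
\begin{equation}\label{bvp}
(H_n-E)u+k_n\varphi_n=0\ \text{ on }B_n\setminus\{0\},\qquad\langle\varphi_n,u\rangle=g_n .
\end{equation}
Splitting off one level at a time shows that it has a unique solution. Its restriction to $B_r$ solves the same problem with the boundary value $(g_r,k_r)$, where
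\begin{equation}\label{inward}
k_r=\frac{k_{r+1}+p_{r+1}g_{r+1}}{\sqrt2},\qquad 1_{B_r'}u=-\frac{k_r}{X_r'}\,u_r',\qquad g_r=\sqrt2\,g_{r+1}+\frac{k_r}{X_r'} .
\end{equation}
The linear map $(g_{r+1},k_{r+1})\mapsto(g_r,k_r)$ has determinant one, and $(g_r,k_r)$ does not depend on the potential in $B_r$. We have $u(0)=g_0$, and the equation in \eqref{bvp} also holds at the origin exactly when $V_0$ equals
\[
\Gamma=E-k_0/g_0 .
\]
We set $\varrho(\infty)=0$.

Theorem \ref{thm:rg} suggests the coordinates
\[
w_r=\lambda_r+\zeta,\qquad e_r=\frac{w_r}{|w_r|},\qquad U_r=2^{r/2}(k_r+w_rg_r),\qquad \wh_B=\frac{2^{-r}W_B}{|X_B-w_r|^2},
\]
where $B$ has level $r$. Define real variables $y_r$ by $1/X_r'-1/w_r=(y_r-i)\im(1/w_r)$. From \eqref{inward} we get $U_r-U_{r+1}=2^{r/2}k_r(w_r/X_r'-1)$ and $\im(U_{r+1}/w_r)=2^{1+r/2}k_r\im(1/w_r)$. Therefore
\begin{gather}
U_r=U_{r+1}+\tfrac12(y_r-i)\,e_r\im(\bar e_rU_{r+1}),\label{U}\\
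\|u\|^2=g_0^2+\sum_{r<n}|U_r-U_{r+1}|^2\,\wh_r',\qquad |U_0|=|g_0|\,|\Gamma-E-\zeta| .\label{norm}
\end{gather}
The real-linear map $U_{r+1}\mapsto U_r$ has determinant $1/2$.

The pairs $(y_r,\wh_r')$ are independent. Let $\pp^*$ be the law under which the $y_r$ are independent with density $P_i$. The errors in Theorem \ref{thm:rg} are summable, so there is $r_0\ge r_1$ such that
\begin{equation}\label{compare}
\pp\le C\,\pp^*\ \text{ on events determined by }(y_r)_{r\ge0},\qquad
\pp\ge\kappa\,\pp^*\ \text{ on those determined by }(y_r)_{r\ge r_0}.
\end{equation}

Two changes of variables connect this recursion with the spectral problem. Both use that the symmetries of the hierarchy act transitively on $B_n$. First, take the boundary value $(1,0)$. Then $\Gamma=V_0-\langle\delta_0,(H_n-E)^{-1}\delta_0\rangle^{-1}$ is a rational function of $E$ with derivative $\|u\|^2/g_0^2$. The solutions of $\Gamma(E)=V_0$ are the eigenvalues with $\psi_E(0)\neq0$, and at these the derivative is $|\psi_E(0)|^{-2}$. Substituting $V_0=\Gamma(E)$ gives, for $F\ge0$,
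\begin{equation}\label{palm}
2^{-n}\,\ee\sum_{E\in\sigma(H_n)\cap I}\ \sum_x|\psi_E(x)|^2F\big(|\psi_E(x)|^2\big)=\int_I\ee\big[\varrho(\Gamma)F\big(g_0^2/\|u\|^2\big)\big]\,dE .
\end{equation}
Second, fix $E$ and let $\ee_x$ refer to the boundary value $(1,-x)$. The map $x\mapsto\Gamma$ is a M\"obius transformation with derivative $g_0^{-2}$. For $V_0=\Gamma$ and almost every $x$ we have $X_{B_n}=x$, $u_{B_n}=u$ and $\wh_{B_n}=\|u\|^2/|U_n|^2$. By symmetry, the factor $2^{-n}W_{B_n}$ in $\wh_{B_n}$ may be replaced by $u_{B_n}(0)^2$ in the following expectation, and we obtain
\begin{equation}\label{bias}
\ee\big[\wh_{B_n}F(X_{B_n},\wh_{B_n})\big]=\int\ee_x\big[\varrho(\Gamma)F\big(x,\|u\|^2/|U_n|^2\big)\big]\frac{dx}{|x-w_n|^2}.
\end{equation}

\begin{lemma}\label{lem:bias}
The following bounds hold uniformly in the boundary value.
\begin{enumerate}[i.]
\item $\ee[\wh_r'F(y_r)]\le C\,\ee^*F(y_r)$ for all $F\ge0$.
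\item $\ee\big[\varrho(\Gamma);\ \|1_{B_r}u\|^2<\eta|U_r|^2\big]\le C\eta$ for all $r\le n$ and $\eta>0$.
\item $\ee\,\varrho(\Gamma)\ge\kappa$ if $n\ge r_1$. In particular, $\nu_n(E)\ge\kappa$ for such $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{bias}, since $\varrho$ is bounded.

For the second, we may take $r=n$ after conditioning on $(g_r,k_r)$. Apply \eqref{bias} with $F(x,t)=G(x)1_{\{t<\eta\}}$, where $G\ge0$. The left side is at most $C\eta\int GP_{w_n}$ by Theorem \ref{thm:rg}. This proves the claim for almost every $x$. The integrand depends only on the direction of the boundary value, and it does so lower semicontinuously. Fatou's lemma extends the bound to all directions.

For the third, we may take $n=r_1$ and replace $\varrho$ by $\varrho_0$ at every site. The potential is then bounded. Hence $1=\langle\varphi_n,u_{B_n}\rangle$ and $X_{B_n}=\langle(H_n-E)\varphi_n,u_{B_n}\rangle$ imply $\wh_{B_n}\ge\kappa$. Now \eqref{bias} and Lemma \ref{lem:mix}.i give the claim for almost every $x$, and the continuity of $\varrho_0$ gives it for all directions.
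\end{proof}

\section{Proof of the Transition}\label{sec:transition}

Let $m_r=\log|U_r|$. Denote by $\theta_r$ and $\theta_r'$ the arguments of $\bar e_rU_{r+1}$ and $\bar e_rU_r$ modulo $\pi$, and put $b_r=|\sin\theta_r|$. In these terms \eqref{U} reads
\begin{equation}\label{step}
R_r:=e^{m_r-m_{r+1}}=\big|\cos\theta_r+\tfrac12(y_r+i)\sin\theta_r\big|,\qquad\cot\theta_r'=y_r+2\cot\theta_r .
\end{equation}
We regard $(U_r)$ as a Markov chain in which the index decreases.

\begin{lemma}\label{lem:mart}
Under $\pp^*$, the sequence $m_n,m_{n-1},\dots,m_0$ is a martingale, and
\begin{equation}\label{exptail}
\pp^*\big(R_r\notin[1/t,t]\ \big|\ U_{r+1}\big)\le Cb_r/t\qquad\text{for }t\ge2 .
\end{equation}
Let $j<l\le n$ and $s^2=1+\sum_{j<r\le l}\alpha_r$. Conditionally on $U_l$,
\begin{equation}\label{var}
\ee^*\sum_{j\le r<l}b_r\le Cs^2,\qquad\ee^*\max_{j\le r\le l}(m_r-m_l)^2\le Cs^2 .
\end{equation}
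If $s\ge2$, each of the two events $\{\pm(m_j-m_l)\ge\kappa s\}$ has conditional probability at least $\kappa$.
\end{lemma}

\begin{proof}
We first condition on $U_{r+1}$ and drop the index $r$. We may assume $b>0$, since otherwise $U_r=U_{r+1}$. For $\im a<0$ one has $\ee^*\log|y-a|=\log|i-a|$. Thus $\ee^*\log R$ is obtained by setting $y=i$ in \eqref{step}, and it equals $\log|e^{i\theta}|=0$. This is the martingale property.

By \eqref{U} we have $|R-1|\le b|y-i|/2$, which gives the upper tail in \eqref{exptail}. If $R<1/t$, then $y$ lies in a fixed interval of length $4/(tb)$. Moreover $|y-i|>1/b$, so that $P_i(y)\le b^2$. This gives the lower tail. For $R\in[1/2,2]$ we have $|\log R|\le\min\{1,b|y-i|\}$, whereas $|y|\ge10/b$ forces $R\ge4$. Altogether,
\begin{equation}\label{moments}
\kappa b\le\ee^*(\log R)^2\le Cb,\qquad\ee^*(\log R)^4\le Cb .
\end{equation}

It remains to compare $\sum b_r$ with $\sum\alpha_r$. The second relation in \eqref{step} gives
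\[
\ee^*\sin^2\theta'=\ee^*\frac1{1+(y+2\cot\theta)^2}=\frac{2}{4+4\cot^2\theta}=\frac{b^2}2,
\]
so $\ee^*|\sin\theta'|\le b/\sqrt2$. Let $\beta_r=|\im(e_r\bar e_{r-1})|=|p_r|\im\zeta/|w_rw_{r-1}|$, which is comparable to $\alpha_r$. Since $\theta_{r-1}=\theta_r'+\arg(e_r\bar e_{r-1})$, we have $|b_{r-1}-\beta_r|\le|\sin\theta_r'|$. Now condition on $U_l$ and sum over $j<r<l$. With $Q=\sum_{j\le r<l}b_r$ this gives
\[
\Big|\ee^*Q-b_{l-1}-\sum_{j<r<l}\beta_r\Big|\le\frac{\ee^*Q}{\sqrt2}.
\]
Hence $\ee^*Q\le Cs^2$, and $\ee^*Q\ge\kappa s^2$ if $s\ge2$. Together with \eqref{moments} and Doob's inequality, this proves \eqref{var}.

The upper bound on $\ee^*Q$ holds for every starting level and starting point, so
\[
\ee^*Q^2\le2\sum_{j\le r<l}\ee^*\Big[b_r\,\ee^*\Big(\sum_{j\le r'\le r}b_{r'}\,\Big|\,U_{r+1}\Big)\Big]\le Cs^4 .
\]
Let $M=m_j-m_l$ and $s\ge2$. Rosenthal's martingale inequality \cite[Thm.~2.12]{HH} and \eqref{moments} give $\ee^*M^4\le C(\ee^*Q^2+\ee^*Q)\le Cs^4$, while $\ee^*M^2\ge\kappa s^2$. H\"older's inequality yields $\ee^*|M|\ge\kappa s$. As $M$ is centered, its positive and negative parts both have mean at least $\kappa s$. The last claim now follows from the Paley--Zygmund inequality.
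\end{proof}

The following proposition is the core of the paper. Its case $r=0$ controls the spreading of the eigenfunctions, and its case $r=n$ controls their coupling to the outside of the block.

\begin{proposition}\label{prop:key}
Let $r\in\{0,n\}$. Uniformly in the boundary value:
\begin{enumerate}[i.]
\item $\ee\log_+(\|u\|^2/|U_r|^2)\le C\ell_n$.
\item For every $\delta>0$ there are $\varepsilon>0$ and $\ell_*<\infty$ such that $\ell_n\ge\ell_*$ implies
\[
\ee\big[\varrho(\Gamma);\ \|u\|^2<e^{\varepsilon\ell_n}|U_r|^2\big]\le\delta .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $A_j=b_j^2(1+y_j^2)\wh_j'$. By \eqref{U} and \eqref{norm},
\[
\|u\|^2\le\max_{j\le n}|U_j|^2\,\Big(C+\sum_{j<n}A_j\Big).
\]
The variable $b_j$ is independent of $(y_j,\wh_j')$. Splitting according to whether $b_j^2(1+y_j^2)$ exceeds $t$, and using \eqref{compare} and Lemma \ref{lem:bias}.i, we find $\ee\min\{1,A_j/t\}\le Ct^{-1/2}\,\ee\,b_j$. By \eqref{var} it follows that $\pp(\sum A_j>t)\le C\ell_n^2t^{-1/2}$, and so $\ee\log(C+\sum A_j)\le C+4\log\ell_n$. The maximum is controlled by \eqref{compare} and \eqref{var}. This proves i.

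For ii, consider first $r=0$. Fix large numbers $K$ and $L$. Because $\alpha_j\le1$, for large $\ell_n$ there are levels $0=l_0<l_1<\dots<l_K\le n$ such that the parameter $s_j$ which Lemma \ref{lem:mart} assigns to the pair $l_{j-1}<l_j$ satisfies
\[
L^{j-K}\ell_n/4\le s_j\le L^{j-K}\ell_n/2 .
\]
Apply that lemma successively for $j=K,\dots,1$. With $\pp^*$-probability at least $1-(1-\kappa)^K$, there is a $j$ with $m_{l_j}-m_{l_{j-1}}\ge\kappa s_j$. By \eqref{var}, each of the events $\{|m_{l_{j-1}}-m_0|\ge\kappa s_j/2\}$ has probability at most $CL^{-2}$. Put $\varepsilon=\kappa L^{-K}/8$. Then, outside an event of probability $(1-\kappa)^K+CKL^{-2}$, some $j$ satisfies $|U_{l_j}|\ge e^{\varepsilon\ell_n}|U_0|$.

Now use \eqref{compare}, and Lemma \ref{lem:bias}.ii with $\eta=e^{-\varepsilon\ell_n}$ at each of the levels $l_j$. The result is
\[
\ee\big[\varrho(\Gamma);\ \|u\|^2<e^{\varepsilon\ell_n}|U_0|^2\big]\le C\big((1-\kappa)^K+KL^{-2}+Ke^{-\varepsilon\ell_n}\big).
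\]
We conclude by choosing $K$, $L$ and $\ell_*$ in this order. For $r=n$ we take levels $n=l_0>l_1>\dots>l_K$ with the same bounds on $s_j$, and apply the lemma in the order $j=1,\dots,K$. The rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Let $n\ge r_1$. By \eqref{palm}, $S_n(E)$ and $\Pi_{n,q}(E)$ are the means of $\log Z$ and $Z^{1-q}$ under the probability measure $\varrho(\Gamma)\,d\pp/\nu_n(E)$, where
\begin{equation}\label{Z}
Z=\frac{\|u\|^2}{g_0^2}=|\Gamma-E-\zeta|^2\,\frac{\|u\|^2}{|U_0|^2}\ge1 .
\end{equation}
We know that $\nu_n(E)\ge\kappa$, that $|\Gamma-E-\zeta|\ge\kappa$, and that $\varrho(\Gamma)|\Gamma-E-\zeta|^2\le C$. Proposition \ref{prop:key}.i therefore gives $S_n(E)\le C\ell_n$. Part ii shows that, for large $\ell_n$, we have $Z\ge\kappa e^{\varepsilon\ell_n}$ with probability at least $1-C\delta$. This gives the lower bound on $1+S_n(E)$, and it shows that $\Pi_{n,q}(E)\to0$ if $\ell_n\to\infty$. If $\ell_n$ is bounded, we use Jensen's inequality $\Pi_{n,q}\ge e^{-(q-1)S_n}$.
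\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
By symmetry it suffices to study the spectral measure $\chi$ of $\delta_0$ for $H$. By spectral averaging, a fixed Lebesgue null set almost surely has $\chi$-measure zero. We may therefore restrict attention to regular energies.

The operators $\sum_{r\le n}p_rE_r+V$ converge to $H$ in the strong resolvent sense. If $\Delta$ is bounded, this follows from the strong convergence of the series. If $V$ is bounded, it follows because the $n$-th operator agrees with $H$ on the range of $1-E_n$, and the union of these ranges is a core. In particular, the spectral measures $\chi_n$ of $\delta_0$ for $H_n$ converge weakly to $\chi$.

\emph{Summable case.} Let $I$ be a bounded open interval whose closure consists of regular energies. Let $\chi_n^\varepsilon$ be the part of $\chi_n$ formed by atoms of mass less than $\varepsilon$. The rest of $\chi_n$ has at most $1/\varepsilon$ atoms, so all its vague limit points are atomic. The continuous part of $\chi$ thus satisfies $\chi^{\rm c}(I)\le\liminf_n\chi_n^\varepsilon(I)$. By Fatou's lemma and Theorem \ref{thm:entropy},
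\[
\ee\,\chi^{\rm c}(I)\le\liminf_{n\to\infty}\frac1{\log(1/\varepsilon)}\int_I\nu_nS_n\,dE\le\frac C{\log(1/\varepsilon)} .
\]
Letting $\varepsilon\to0$ shows that $\chi$ is pure point.

\emph{Non-summable case.} For $z\in\cp$ let $\Gamma(z)=V_0-\langle\delta_0,(H-z)^{-1}\delta_0\rangle^{-1}$. This is a Herglotz function which does not depend on $V_0$. For almost every $E$ the limit $\Gamma(E+i0)$ almost surely exists and is finite. Fix such a regular $E$.

For $l>n$, the vector $(H_l-z)^{-1}\delta_0$ obeys \eqref{bvp} and \eqref{inward} with $z$ in place of $E$, starting from $k_l=0$. Its boundary value at level $n$, viewed as a point of the complex projective line, depends only on the potential outside $B_n$. This point is the preimage of $(g_0,k_0)$ under an invertible matrix, and the matrix has a real invertible limit as $z\to E$. We may thus let $l\to\infty$ and then $z=E+i\eta\to E$. It follows that $\Gamma(E+i0)$ is produced by \eqref{inward} from a complex boundary value at level $n$ which is independent of the potential in $B_n$.

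Let $U_r$ and $\tilde U_r$ be the chains generated by the real and imaginary parts of this boundary value. After multiplying it by $i$ if necessary, we have $|\tilde U_n|\le|U_n|$. At level zero,
\[
|\im(\overline{U_0}\,\tilde U_0)|=|g_0|^2\,\im\zeta\,\im\Gamma,\qquad|U_0|^2\le C|g_0|^2(1+|\Gamma|^2).
\]
Each step of \eqref{U} has determinant $1/2$, and hence
\[
\frac{\im\Gamma(E+i0)}{1+|\Gamma(E+i0)|^2}\le C2^{-n}e^{2(m_n-m_0)} .
\]
Since $\ee|m_n-m_0|\le C\ell_n\le C\sqrt{n+1}$, the right side tends to zero in probability. So $\Gamma(E+i0)$ is almost surely real, and $\chi$ has no absolutely continuous part.

The boundary values at all levels may now be taken real. Keeping only the sites in $B_n$, we obtain
\[
D(E):=\lim_{\eta\downarrow0}\frac{\im\Gamma(E+i\eta)}\eta=\lim_{\eta\downarrow0}\frac{\|(H-E-i\eta)^{-1}\delta_0\|^2}{|\langle\delta_0,(H-E-i\eta)^{-1}\delta_0\rangle|^2}\ge\frac{\|u\|^2}{g_0^2}\ge\kappa\,\frac{\|u\|^2}{|U_0|^2}.
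\]
As $\ell_n\to\infty$, Proposition \ref{prop:key}.ii gives $\ee[\varrho(\Gamma(E+i0));\,D(E)<\infty]=0$.

We finish with two facts from rank-one perturbation theory \cite{SW,AW}. All atoms of $\chi$ lie in the set $\{D<\infty\}$, which does not depend on $V_0$. Moreover, when $\Gamma$ has real boundary values, the average of $\chi$ over $V_0$ is $\varrho(\Gamma(E+i0))\,dE$. The expected total mass of the atoms is therefore zero.
\end{proof}

\section{Proof of Multifractality}\label{sec:multi}

In this section $p_r=(-1)^{r-1}p$, so that $\ell_n\asymp\sqrt n$, and constants may depend on $q$. The directions $e_r$ alternate between two values, whose relative angle $\omega=\arg(e_1\bar e_0)$ satisfies $\sin\omega\ne0$. The law of the step \eqref{step} is invariant under a simultaneous change of sign of $\theta$ and $\theta'$. Replacing $\theta_r$ by $(-1)^r\theta_r$ therefore makes the chain homogeneous under $\pp^*$, with transition $\theta\mapsto\omega-\theta'$. For $0\le s<1$ define
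\[
(\mathcal L_sF)(\theta)=\ee^*\big[R^{-2s}F(\omega-\theta')\,\big|\,\theta\big].
\]

\begin{lemma}\label{lem:kernel}
The operator $\mathcal L_s^3$ has a kernel on $(\rr/\pi\mathbb Z)^2$ with values in $[\kappa,C]$.
\end{lemma}

\begin{proof}
Write $t=\cot\theta$ and $t'=\cot\theta'$. Then $R^{-2}=4(1+t^2)/(1+t'^2)$, and the law of $\theta'$ weighted by $R^{-2s}$ has the density
\[
K(\theta,\theta')=\frac{4^s}{\pi}\,\frac{(1+t^2)^s(1+t'^2)^{1-s}}{1+(t'-2t)^2}.
\]
For $\theta=0$ it is the unit mass at $0$. We need three properties of $K$.
\begin{itemize}
\item $\int K\,d\theta'\le2$, because $\ee^*R^{-2}\le2$.
\item $K\le C$ if one of $t$, $t'$ is confined to a bounded set.
\item $\int K\,d\theta\le C$. For $s=0$ and $s=1$ this is an explicit Cauchy integral, and H\"older's inequality covers the values in between.
\end{itemize}
After one step, at least one of $|\sin\theta'|$ and $|\sin(\omega-\theta')|$ is no smaller than $|\sin\omega|/2$. In the first case the kernel of the first step is bounded, and in the second case that of the second step is. The two integral bounds then show that $\mathcal L_s^2$, and hence $\mathcal L_s^3$, has a bounded kernel.

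For the lower bound, note that the event $\{|t'-\cot\omega|\ge1/2,\ R\le C\}$ has probability at least $1/2$ for every $\theta$. On this event the second step starts from a bounded $t$, where $K\ge\kappa\sin^2\theta'$. After two steps the weighted density of the new angle $\theta$ is therefore at least
\[
\kappa\sin^2(\omega-\theta)=\kappa\sin^2\omega\,\frac{(t-\cot\omega)^2}{1+t^2}.
\]
In the third step we integrate only over $|t-t'/2|\le1$, where $K\,d\theta\ge\kappa\,dt$. The result is bounded below uniformly in $t'$.
\end{proof}

By Jentzsch's theorem, $\mathcal L_s^3$ has a simple isolated leading eigenvalue $e^{3\Lambda(s)}$, and its eigenfunction is bounded above and below. Consequently, uniformly in $U_l$,
\begin{equation}\label{growth}
\ee^*\big[|U_l/U_j|^{2s}\,\big|\,U_l\big]\asymp e^{(l-j)\Lambda(s)}\qquad(j\le l).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:multi}.i]
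Let $s=1-q$, so that $\Pi_{n,q}\asymp\ee[\varrho(\Gamma)Z^s]$ with $Z$ as in \eqref{Z}. Jensen's inequality and the martingale property give $\Lambda(s)\ge0$. We use \eqref{norm}, the subadditivity of $x\mapsto x^s$, the bound $\wh^s\le1+\wh$ and Lemma \ref{lem:bias}.i to get
\[
\ee[\varrho(\Gamma)Z^s]\le C\sum_{r\le n}\ee^*|U_r/U_0|^{2s}\le C(n+1)e^{n\Lambda(s)} .
\]

For the lower bound, note that $k_n=0$ implies $b_{n-1}=|\sin\omega|$. Hence $|U_{n-1}-U_n|\ge\kappa|U_n|$, and so also $|U_{n-1}-U_n|\ge\kappa|U_{n-1}|$. A single term of \eqref{norm} then gives
\[
Z\ge\kappa\,\wh_{n-1}'\,|U_{n-1}/U_{r_0}|^2\,|U_{r_0}/U_0|^2 .
\]
We integrate these factors from right to left. Lemma \ref{lem:bias}.iii, \eqref{var} and Jensen's inequality show that $\ee[\varrho(\Gamma)|U_{r_0}/U_0|^{2s}\,|\,U_{r_0}]\ge\kappa$. The middle factor contributes at least $\kappa e^{n\Lambda(s)}$, by \eqref{compare} and \eqref{growth}. Finally, \eqref{bias} at level $n-1$ gives
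\[
\ee(\wh_{n-1}')^s=\int\ee_x\Big[\varrho(\Gamma)\big(\|u\|^2/|U_{n-1}|^2\big)^{s-1}\Big]\frac{dx}{|x-w_{n-1}|^2}\ge\kappa e^{-C\sqrt n},
\]
where we used Jensen's inequality, Lemma \ref{lem:bias}.iii and Proposition \ref{prop:key}.i. This proves the asymptotics, with
\[
\tau(q)=-\Lambda(1-q)/\log2 .
\]

The operators $\mathcal L_s^3$ form an analytic family of Hilbert--Schmidt operators in the strip $0<\operatorname{Re}s<1$, so $\Lambda$ is real analytic on $(0,1)$. It is convex by \eqref{growth}. Since $\log R$ is centered and has the tails \eqref{exptail}, we have $\Lambda(s)\le Cs^2$ for small $s$. Next, every invertible real $2\times2$ matrix $A$ satisfies
\[
\int_{|U|=1}|AU|^{-2s}\,dU=|\det A|^{1-2s}\int_{|U|=1}|AU|^{-2(1-s)}\,dU .
\]
To see this, take $AU/|AU|$ as the new variable and use that $A^{-1}$ and $A/\det A$ have the same singular values. We apply the identity to the map $U_n\mapsto U_0$, whose determinant is $2^{-n}$. By \eqref{growth},
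\[
\Lambda(s)-\Lambda(1-s)=(2s-1)\log2 .
\]
This is incompatible with $0\le\Lambda(s)\le Cs^2$ if $\Lambda$ is affine. Being analytic and convex, $\Lambda$ is therefore strictly convex, and hence positive. These are the asserted properties of $\tau$.
\end{proof}

The IPRs with $q>1$ are dominated by the rare event that $|U_0|$ is nearly the largest of the $|U_r|$. We estimate its probability by a device for processes with stationary increments which is due to G.~Molchan \cite{Molchan}. Put $\Sigma_n=\sum_{r=0}^n|U_r/U_0|^2$.

\begin{lemma}\label{lem:persist}
For large $n$, all $t\ge1$ and every $U_n$,
\[
\pp^*\Big(\max_{r\le n}m_r-m_0\le t\Big)\le\frac{Ct^2}{\sqrt n},\qquad\pp^*\big(\Sigma_n\le(\log n)^C\big)\ge\frac\kappa{\sqrt n}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:kernel} with $s=0$, the chain of angles has a stationary law. From any starting point, its law after three steps is comparable to this one. We first work with the stationary chain, denoted by $\pp^\circ$. The increments of $m_r$ are then stationary and centered.

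Let $M_n=\ee^\circ\max_{r\le n}(m_r-m_0)\le C\sqrt n$, and let $\pi_n(t)$ be the first probability in the lemma, taken under $\pp^\circ$. We may assume $t^2\le\sqrt n$. By Lemma \ref{lem:mart} there is $l\le Ct^2$ such that, given $U_l$, we have $m_0-m_l\ge t+1$ with probability at least $\kappa$. For $j<n$ it follows that
\[
M_{j+l}-M_j=\ee^\circ\Big[\max_{0\le r\le j+l}m_r-\max_{l\le r\le j+l}m_r\Big]\ge\kappa\,\pi_j(t)\ge\kappa\,\pi_n(t).
\]
Summing over $j$ gives $\kappa n\,\pi_n(t)\le lM_{n+l}\le Ct^2\sqrt n$. Discarding three steps, we obtain the first bound for an arbitrary starting point.

Next let $\Phi_n=\ee^\circ\log\Sigma_n$. Lemma \ref{lem:mart} shows that $\Phi_n\asymp\sqrt n$. By stationarity,
\[
\Phi_{n+1}-\Phi_n=\ee^\circ\log\big(1+R_0^2/\Sigma'\big),\qquad\Sigma'=\sum_{r=1}^{n+1}|U_r/U_1|^2 .
\]
This difference decreases in $n$. It is therefore at least $(\Phi_{Ln}-\Phi_n)/(Ln)\ge\kappa n^{-1/2}$ for a large fixed integer $L$. On the other hand, $\Sigma'$ has the law of $\Sigma_n$, and integrating over $R_0$ with \eqref{exptail} bounds the difference by $C\,\ee^\circ\Sigma_n^{-1/2}$. Thus
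\[
\kappa n^{-1/2}\le\ee^\circ\Sigma_n^{-1/2}\le\pp^\circ\big(\Sigma_n\le(\log n)^6\big)+(\log n)^{-3}\pi_n(\log n)+n^{-1},
\]
and the last two terms are $o(n^{-1/2})$.

For an arbitrary starting point we conclude that $\pp^*(\Sigma_{n-3}\le(\log n)^6)\ge\kappa n^{-1/2}$. Remove from this event the part on which one of the first three steps has $|\log R_r|>3\log\log n$. By \eqref{exptail} and the first bound, that part has probability $o(n^{-1/2})$. On the remainder, $\Sigma_n\le(\log n)^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:multi}.ii]
By Lemma \ref{lem:bias}.ii and a union bound, $\|u\|^2\ge n^{-2}\max_r|U_r|^2$ outside an event whose $\varrho(\Gamma)$-weighted measure is at most $C/n$. Hence
\[
\Pi_{n,q}(E)\le\frac Cn+C\,\pp^*\Big(\max_{r\le n}m_r-m_0\le C\log n\Big)\le\frac{C(\log n)^2}{\sqrt n}.
\]

For the lower bound, apply Lemma \ref{lem:persist} to the levels from $r_0$ to $n$. For $r\ge r_0$, Lemma \ref{lem:bias}.i and \eqref{compare} give $\ee[\wh_r'\,|\,y_r]\le C$. By \eqref{norm} and Markov's inequality conditional on the $y_r$,
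\[
\pp\big(\|1_{B_n\setminus B_{r_0}}u\|^2\le(\log n)^C|U_{r_0}|^2\big)\ge\kappa n^{-1/2}.
\]
Now condition on the potential outside $B_{r_0}$. For large $C$, the event
\[
\big\{\|1_{B_{r_0}}u\|^2+|U_{r_0}|^2\le C|U_0|^2,\ |\Gamma|\le C\big\}
\]
has $\varrho(\Gamma)$-weighted measure at least $\kappa$. This follows from Lemma \ref{lem:bias}.iii, Proposition \ref{prop:key}.i, \eqref{var} and the decay of $\varrho$. On the intersection of the two events $Z\le(\log n)^C$, and so $\Pi_{n,q}(E)\ge n^{-1/2}(\log n)^{-C}$.
\end{proof}

\section{Proof of Poisson Statistics}\label{sec:poisson}

We return to a general sequence $\p$. As in \cite{Minami,Krit2,vSW}, we approximate $\mu_n$ by a sum of many independent processes. Let $B$ be a block of level $r$ with halves $B'$ and $B''$. The ratio of the characteristic polynomials of $H_B$ and $H_{B'}\oplus H_{B''}$ is $X_B/(X_B-p_r)$. Since the eigenvalues interlace, we have for $f\in C_c^1(\rr)$
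\begin{equation}\label{shift}
\tr f(H_B)-\tr f(H_{B'}\oplus H_{B''})=\int f'(t)\,\xi_B(t)\,dt .
\end{equation}
Here $\xi_B(t)=\operatorname{sgn}p_r$ if $X_B(t)$ lies between $0$ and $p_r$, and $\xi_B(t)=0$ otherwise. In particular,
\begin{equation}\label{telescope}
\int f\,(\nu_r-\nu_{r-1})\,dt=2^{-r}\int f'(t)\,\ee\,\xi_{B_r}(t)\,dt .
\end{equation}
The argument in \cite{vSW} rests on the smallness of $\xi_B$, which fails at the critical point. We show that $\xi_B$ is always nearly constant on the scale of the level spacing. This suffices because $\int f'=0$.

\begin{lemma}\label{lem:decouple}
Fix $f\in C_c^1(\rr)$ and $j\ge0$, and let $B=B_{n-j}$. Then
\[
\lim_{n\to\infty}\ee\,\Big|\int f'(s)\,\xi_B(E+2^{-n}s)\,ds\Big|=0 .
\]
\end{lemma}

\begin{proof}
Let $r=n-j$, and suppose first that $\sum\alpha_l<\infty$. The mass which $P_{\lambda_r+i}$ assigns to the interval between $0$ and $p_r$ is $|\arctan\lambda_r-\arctan\lambda_{r-1}|/\pi$. Either this mass or its complement is at most $\alpha_r$. By Theorem \ref{thm:rg}, there is a number $c_r\in\{0,\pm1\}$ such that $\ee|\xi_B(t)-c_r|\le C\alpha_r$ for all $t$ near $E$. The claim follows because $\alpha_r\to0$.

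Now let $\sum\alpha_l=\infty$. By \eqref{bias} and Proposition \ref{prop:key}.ii, we have $\ee[\wh_B;\,\wh_B\le K]\to0$ for every $K$. Since $\ee\,\wh_B\le C$, this means that $\wh_B\to0$ in probability. As $|X_B-w_r|$ is tight, also $2^{-n}W_B\to0$ in probability.

The rational function $G(s)=X_B(E)-X_B(E+2^{-n}s)$ is real on $\rr$ and maps $\cp$ into itself. Its partial fraction expansion gives $|G(i)|\le G'(0)=2^{-n}W_B$. Such a function maps the distribution $P_i$ to $P_{G(i)}$, see \cite{ubiquity}. Hence $G\to0$ in measure with respect to $P_i(s)\,ds\,d\pp$. On the other hand, $X_B(E)$ has a bounded density, so it is within $\varepsilon$ of $\{0,p_r\}$ with probability at most $C\varepsilon$. It follows that $\xi_B(E+2^{-n}s)-\xi_B(E)\to0$ in measure, and bounded convergence completes the proof.
\end{proof}

The second case does not depend on the location of the two points $0$ and $p_r$. It therefore applies to the addition of any multiple of $|\varphi_n\rangle\langle\varphi_n|$ to $H_n$, as claimed after Theorem \ref{thm:poisson}.

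\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Lemma \ref{lem:bias}.iii gives $\nu\ge\kappa$ near $E$. By Theorem \ref{thm:rg},
\[
\ee\,\xi_{B_r}(t)=\int_0^{p_r}P_{\lambda_r+\zeta(t)}(x)\,dx+\mathcal O(2^{-\kappa r}),
\]
and the main term is continuous in $t$ uniformly in $r$. Summing \eqref{telescope}, we get for $f\in C_c^1(\rr)$
\[
\int f(s)\,\nu(E+2^{-n}s)\,ds-\ee\,\mu_n(f)=\sum_{r>n}2^{n-r}\int f'(s)\,\ee\big[\xi_{B_r}(E+2^{-n}s)-\xi_{B_r}(E)\big]\,ds\longrightarrow0 .
\]
Since $E$ is a Lebesgue point, $\ee\,\mu_n(f)\to\nu(E)\int f$.

Fix $K$ and let $\tilde\mu_n(f)=\tr f(2^n(H_{n-K}-E))$. By \eqref{shift} and Lemma \ref{lem:decouple}, $\mu_n(f)$ differs from a sum of $2^K$ independent copies of $\tilde\mu_n(f)$ by a term which tends to zero in $L^1$. Let $f\ge0$ be supported in a bounded interval $J$. Minami's estimate \cite{Minami,AW} states that $\ee[\tilde\mu_n(J)(\tilde\mu_n(J)-1)]\le C(2^{-K}|J|)^2$, and therefore
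\[
\ee\,e^{-\tilde\mu_n(f)}=1-\ee\,\tilde\mu_n(1-e^{-f})+\mathcal O(4^{-K}).
\]
We already know that $2^K\,\ee\,\tilde\mu_n(1-e^{-f})\to\nu(E)\int(1-e^{-f})$. Raise the last display to the power $2^K$, and let first $n$ and then $K$ tend to infinity. This gives
\[
\lim_{n\to\infty}\ee\,e^{-\mu_n(f)}=\exp\Big(-\nu(E)\int\big(1-e^{-f(s)}\big)\,ds\Big),
\]
which is the Laplace functional of the Poisson process.
\end{proof}

\appendix
\section{The First Renormalization Steps}\label{app}

This appendix contains the proof of Lemma \ref{lem:mix}. In the variable $1/X$, the map $T_0$ is a convolution followed by a dilation.

\emph{Positivity.} Choose $j$ with $E-\lambda_j\in\Omega$ and $\lambda_r\ne\lambda_j$ for all $r<j$. Let $\varrho_0\le\varrho$ be a continuous bump function which is positive at $E-\lambda_j$, and start the flow from $\varrho_0$. The convolution of two functions which are bounded below near a point $y$ is bounded below near $2y$. By induction, $f_r\ge\kappa$ near $\lambda_r-\lambda_j$ for all $r\le j$. For $r=j$ this says that the density of $1/X$ is at least $\kappa y^{-2}$ for $|y|\ge C$. The convolution of this density with itself is at least $\kappa/(1+y^2)$ on all of $\rr$. Hence $f_{j+1}\ge\kappa P_i$. By \eqref{cauchy}, such a bound persists for any fixed number of further steps. This proves part i with $r_1=\max\{3,j+1\}$.

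\emph{Signed mixtures.} We identify $\rr\cup\{\infty\}$ with the unit circle through $e^{i\vartheta}=(x-i)/(x+i)$, and we represent a density $f$ by
\[
f/P_i=c_0+\sum_{k\ge1}c_k\cos(k\vartheta+\vartheta_k),\qquad c_k\ge0 .
\]
Then $P_a$ becomes the Poisson kernel of the disc at a point whose modulus $t$ satisfies $(1-t)^{-1}\asymp1+h(a,i)$. Let $\mathcal K_s$ be the class of functions $\int P_a\,\gamma(da)$, where $\gamma$ is a signed measure with $\int(1+h(a,i))^s\,|\gamma|(da)<\infty$. It has the following properties.
\begin{itemize}
\item $T_p$ maps $\mathcal K_s\times\mathcal K_s$ into $\mathcal K_s$, by \eqref{cauchy} and the convexity inequality in \eqref{defect}.
\item If $f\in\mathcal K_s$, then $c_k\le Ck^{-s}$, because $t^k\le C(k(1-t))^{-s}$.
\item If $\sum c_kk^s<\infty$, then $f\in\mathcal K_s$. Indeed, $\cos(k\vartheta+\vartheta_k)$ is the Poisson integral of $2\cos(k\vartheta+\vartheta_k)$ at the radius $2^{-1/k}$.
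\end{itemize}
In particular, $T_p$ preserves smoothness on the circle.

\emph{Smoothing.} Say that $f$ has order $m$ if the $m$-th distributional derivative of $f/P_i$ on the circle is a finite measure, and $f/P_i$ is smooth outside a finite set. By Assumption \ref{ass}, $f_0$ has order one. Suppose that $f$ has order $m$ and is smooth near $x=0$. Write $f=f^{(1)}+f^{(2)}$, where $f^{(1)}$ is smooth and $f^{(2)}$ vanishes near $0$. In the variable $1/X$, the part $f^{(2)}$ has compact support.

The term $T_0(f^{(1)},f^{(1)})$ is smooth. So is $T_0(f^{(1)},f^{(2)})$, which is an average of translates of a smooth density over a compact set. The term $T_0(f^{(2)},f^{(2)})$ comes from a convolution of compactly supported functions. It has order $2m$, and its singular points are harmonic means of singular points of $f$. Thus $T_p(f,f)$ has order $2m$.

As long as this step can be repeated, the singular points of $f_r$ are values of $X_{B_r}$ for potentials with values in $\mathcal S$. For $r\le2$ these values are non-zero, because $E$ is regular. Hence $f_3$ has order $8$, and so it belongs to $\mathcal K_4$. The same is then true of $f_{r_1}$, whose coefficients therefore satisfy $c_k\le Ck^{-4}$.

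\emph{Positive mixtures.} The function $c_k(2+\cos(k\vartheta+\vartheta_k))$ is the Poisson integral, at the radius $2^{-1/k}$, of the non-negative function $2c_k(1+\cos(k\vartheta+\vartheta_k))$. By part i, for large $K$ the remainder
\[
f_{r_1}/P_i-\sum_{k>K}c_k\big(2+\cos(k\vartheta+\vartheta_k)\big)
\]
is a strictly positive trigonometric polynomial. It is therefore the Poisson integral of a positive trigonometric polynomial at some radius close to one. This represents $f_{r_1}$ as a positive mixture $\ee P_a$, with
\[
\ee\,h(a,i)^2\le C+C\sum_{k>K}c_kk^2\le C .
\]

The construction involves only $E$ and $p_1,\dots,p_{r_1}$. The singular points depend continuously on these parameters, and the same $\varrho_0$ and the same cutoff functions work for all nearby values. The constants are thus locally uniform in $(E,\p)$. \qed

\end{document}
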